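\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Defn}[Thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\RP}{\R\mathrm{P}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Spin}{\mathrm{Spin}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Int}{int}

\title[Double points and embeddings of $7$-manifolds]{Double point classes and an embedding of every orientable $7$-manifold in $\R^{11}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the double point obstruction to embedding a closed $7$-manifold in $\R^{11}$ vanishes whenever the manifold is orientable, and that there is no other obstruction, although these dimensions lie outside the metastable range. It follows that every closed orientable $7$-manifold embeds smoothly in $\R^{11}$. The number $11$ cannot be lowered and orientability cannot be dropped.
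\end{abstract}
\maketitle

\section{Introduction}

Haefliger proved in \cite{Hae63} that for $2m\geq 3n+3$ a closed $n$-manifold $M$ embeds smoothly in $\R^m$ exactly when there is a $\Z/2$-equivariant map $M\times M\setminus\Delta\to S^{m-1}$. For $7$-manifolds this criterion stops at $\R^{12}$. Recently Gdesz \cite{Gde25} embedded $\RP^7$ smoothly in $\R^{11}$. He classified spin bundles over $\CP^3$ and used the classification to find $\RP^7$, as a circle bundle, inside a normal bundle of $\CP^3$. We show that this is an instance of a general theorem: \emph{every closed orientable smooth $7$-manifold embeds smoothly in $\R^{11}$} (Theorem \ref{thm:main}). The result is optimal, since $\SU(3)/\SO(3)\times S^2$ does not embed in $\R^{10}$ and the non-orientable manifold $\RP^4\times\RP^2\times S^1$ does not embed in $\R^{11}$.

In Section \ref{sec:classes} we express the existence of an equivariant map to $S^{10}$ as the vanishing of a bordism class of double points, in the manner of Dax \cite{Dax72}. This class contains a primary, a secondary and a tertiary obstruction. In Section \ref{sec:vanishing} we show that all three vanish for orientable manifolds. The higher two are reduced to bordism invariants of a manifold with a single cohomology class, which can be evaluated on generators. For the tertiary obstruction the generator turns out to be $\RP^7$. Only its piecewise linear embedding in $\R^{11}$, due to Rees \cite{Ree71}, is needed at this point, so we also obtain a new proof of the theorem of Gdesz.

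In Section \ref{sec:embedding} we extend Haefliger's criterion to all closed $7$-manifolds in $\R^{11}$ (Theorem \ref{thm:criterion}). Following Haefliger and Hirsch \cite{HH63} we first embed the complement of a disc. We then construct the missing disc by ambient surgery, as in \cite{Hae62} and \cite{KM63}, using two special properties of $\SO(4)$. The proofs of three lemmas are postponed to Section \ref{sec:proofs}.

Our theorem is the seven-dimensional counterpart of Hirsch's theorem that orientable $3$-manifolds embed in $\R^5$ \cite{Hir61}. For orientable $7$-manifolds, embeddings in $\R^{13}$ are provided by \cite{HH63}, and the work of Bausum \cite{Bau75} and Thomas \cite{Tho76} on embeddings in $\R^{2n-2}$ concerns $\R^{12}$. As far as we know, $\R^{11}$ had been reached only for special classes. The closest results are those of Skopenkov \cite{Sko02}, who embedded homologically $2$-connected $7$-manifolds in $\R^{11}$ and proved a piecewise linear version of Haefliger's criterion outside the metastable range under connectivity assumptions.

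\section{Double point classes of $7$-manifolds}\label{sec:classes}

All manifolds are smooth. Homology and cohomology have $\Z/2$ coefficients unless others are shown.

Let $Z$ be a connected CW-complex with an oriented stable vector bundle $\nu$ of virtual dimension $0$, and put $w=w_2(\nu)$. Let $T$ be the involution of $Z\times Z$ exchanging the factors, let $\Delta$ be the diagonal, and put
$$B=S^\infty\times_{\Z/2}(Z\times Z),\qquad A=\RP^\infty\times Z\subset B.$$
We write $L$ for the line bundle over $B$ pulled back from $\RP^\infty$, and $a$ for $w_1(L)$. The sphere bundle of $L$ is homotopy equivalent to $Z\times Z$, and $\tr\colon H^*(Z\times Z)\to H^*(B)$ denotes the transfer of this double cover. For $y\in H^j(Z)$ let $P(y)\in H^{2j}(B)$ be Steenrod's external square. The following is classical, see \cite{SE62} and \cite{Hae61}.

\begin{Prop}\label{prop:steenrod}
The classes $a^iP(y)$ and $\tr(u)$ span $H^*(B)$. An element of $H^*(B)$ is determined by its restrictions to $Z\times Z$ and to $A$. These are given by $a|_{Z\times Z}=0$ and
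\begin{align*}
P(y)|_{Z\times Z}&=y\otimes y, & P(y)|_A&=\textstyle\sum_i a^{|y|-i}\,\Sq^iy,\\
\tr(u)|_{Z\times Z}&=u+Tu, & \tr(u)|_A&=0.
\end{align*}
In particular $P(y+y')=P(y)+P(y')+\tr(y\otimes y')$.
\end{Prop}

A bundle $\xi$ over $Z$ gives a bundle $\xi^{(2)}=S^\infty\times_{\Z/2}(\xi\times\xi)$ over $B$. This construction is additive, takes the trivial line to $1\oplus L$, and satisfies $\xi^{(2)}|_A=\xi\oplus(\xi\otimes L)$. Since $\nu$ is oriented and has dimension $0$, we have $w_1(\nu\otimes L)=0$ and $w_2(\nu\otimes L)=w$. Hence
\begin{equation}\label{eq:spin}
w_1(\nu^{(2)}|_A)=0,\qquad w_2(\nu^{(2)}|_A)=0.
\end{equation}
For $k=3,4$ we consider the Thom spectra
$$B_k=B^{\,\nu^{(2)}+k(L-1)},\qquad A_k=A^{\,\nu^{(2)}+k(L-1)},\qquad E_k=B_k/A_k,$$
and also $X=(Z\times Z)^{\nu\times\nu}$ and $Y=Z^{\nu\oplus\nu}$. All the Thom classes have degree $0$ and are denoted by $U$. We omit $U$ when evaluating on homology classes. The spectra $E_k$ have no homotopy below degree $1$.

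The sphere bundle of $L$ gives compatible cofibre sequences $X\to B_3\to\Sigma B_4$ and $Y\to A_3\to\Sigma A_4$, and so a map $\gamma\colon E_3\to\Sigma E_4$. If $F$ denotes the homotopy pushout of $X\leftarrow Y\to A_3$, we obtain a cofibre sequence
\begin{equation}\label{eq:cofibre}
F\longrightarrow B_3\longrightarrow\Sigma E_4.
\end{equation}
Its second map is the projection $B_3\to E_3$ followed by $\gamma$. For $u\in H^*(B,A)$ it pulls $uU$ back to $(a\cdot u|_B)U$.

\begin{Lem}\label{lem:sq}
Let $u\in H^*(Z\times Z)$, $x\in H^1(Z)$, $y\in H^2(Z)$ and $\epsilon\in\Z/2$. Then:
\begin{enumerate}
\item in $H^*(X)$ we have $\Sq^2(uU)=\big(\Sq^2u+(w\otimes1+1\otimes w)u\big)U$;
\item in $H^*(A_3)$ we have $\Sq^2\big((y+ax+\epsilon a^2)U\big)=P(y)|_A\,U$;
\item in $H^*(B_3)$ we have $\Sq^2(P(x)U)=\big(P(x^2)+\tr(x\otimes wx)\big)U$.
\end{enumerate}
\end{Lem}
\begin{proof}
Part (1) is the Cartan formula. By \eqref{eq:spin}, on $A_3$ we have
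$$\Sq^2(\alpha U)=(\Sq^2\alpha+a\,\Sq^1\alpha+a^2\alpha)U.$$
This is $P(y)|_AU$ for $\alpha=y$, and it is zero for $\alpha=ax$ and for $\alpha=a^2$, which gives (2). By (1) and (2) the two sides of (3) agree on $Z\times Z$ and on $A$, so they are equal by Proposition \ref{prop:steenrod}.
\end{proof}

Now let $M$ be a closed $7$-manifold with a map to $Z$ and an isomorphism of the pullback of $\nu$ with $7-TM$. Such data form the bordism group $\Omega_7(Z;\nu)$. Compactify $M\times M\setminus\Delta$ by adding the sphere bundle of $TM$, and let $V$ be the quotient of the result by $T$. It is a compact $14$-manifold whose boundary is the projective bundle of $TM$. There is an evident map $(V,\partial V)\to(B,A)$, and
$$TV=(TM)^{(2)}=7+7L-\nu^{(2)}.$$
A smooth map $f\colon M\to\R^{7+k}$ determines a section $s_f$ of $(7+k)L$ over $V$. In the interior it is a positive multiple of $f(p)-f(q)$, and on the boundary it is given by $df$. For generic $f$ this section and its restriction to $\partial V$ are transverse to zero. Its zero set is then a $(7-k)$-manifold with boundary in $\partial V$ and with stable normal bundle $\nu^{(2)}+k(L-1)$.

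\begin{Defn}
The \emph{double point class} $c_k(M)\in\pi_{7-k}(E_k)$ is the class of this zero set under the Pontrjagin--Thom construction.
\end{Defn}

It does not depend on $f$, since any two sections are homotopic, and it is natural in $(Z,\nu)$. We use the same symbol for its image in $ko_{7-k}(E_k)$, where $ko$ is connective real $K$-theory. The unit map from the sphere spectrum to $ko$ is $3$-connected, so $\pi_3(E_4)=ko_3(E_4)$ and no information about $c_4$ is lost.

\begin{Lem}\label{lem:classes}
The double point classes have the following properties.
\begin{enumerate}
\item If $Z=M$, then $c_4(M)=0$ if and only if there is an equivariant map $M\times M\setminus\Delta\to S^{10}$.
\item $\gamma_*c_3(M)=\pm c_4(M)$.
\item If $M$ immerses in $\R^{11}$, then $\partial c_4(M)=0$ in $\pi_2(A_4)$.
\item $c_k$ defines a homomorphism $\Omega_7(Z;\nu)\to\pi_{7-k}(E_k)$.
\end{enumerate}
\end{Lem}
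\begin{proof}
(1) In this case $B$ is the homotopy pushout of $A\leftarrow\partial V\to V$. So $E_k$ is the Thom spectrum of $(7+k)L-TV+(7-k)$ over $(V,\partial V)$. Atiyah duality identifies $\pi_{7-k}(E_k)$ with the stable cohomotopy of $V$ twisted by $(7+k)L$, and $c_k(M)$ with the cohomotopy Euler class of this bundle. For a bundle of rank $r$ over a complex of dimension at most $2r-3$ this class is the only obstruction to a nowhere zero section \cite{Cra80}. Here $r=11$ and $\dim V=14$, and sections of the sphere bundle of $11L$ correspond to equivariant maps to $S^{10}$.

(2) Write $f=(f',f'')\colon M\to\R^{10}\times\R$. The zero set of $s_f$ is cut out of the zero set of $s_{f'}$ by a section of $L$, and this is the geometric description of $\gamma$.

(3) If $f$ is an immersion, then $s_f$ has no zeros on $\partial V$.

(4) For a disjoint union choose maps with disjoint images. For a bordism $W$ between $M$ and $M'$ apply the same construction to a generic map $W\to\R^{7+k}\times[0,1]$ which is a product near the two ends and takes the interior to the interior. The zero set has stable normal bundle $(8+k)L-(TW)^{(2)}$, which is stably $\nu^{(2)}+k(L-1)$. It is a bordism over $(B,A)$ between the zero sets belonging to $M$ and $M'$.
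\end{proof}

\section{Vanishing of the double point class of an orientable $7$-manifold}\label{sec:vanishing}

In this section $M$ is a closed connected oriented $7$-manifold. We take $Z=M$ unless we say otherwise, so that $w=w_2(M)$, and we write $\int u$ for $\langle u,[M]\rangle$. The total Wu class of $M$ is $1+w$. Hence the total Stiefel--Whitney class is $1+w+w_3+w^2$, and the Wu formulas give
\begin{equation}\label{eq:wu}
\Sq^1w=w_3,\qquad \Sq^2w_3=ww_3,\qquad w_3^2=w^3,\qquad \overline w_4=0,
\end{equation}
where $\overline w_4$ is the normal Stiefel--Whitney class. We will need two lemmas about $c_3(M)$. Both are proven in Section \ref{sec:proofs}.

\begin{Lem}\label{lem:lift}
The class $c_3(M)\in ko_4(E_3)$ is the image of an element $h\in ko_4(B_3)$.
\end{Lem}

Define $v\in H_5(M\times M)$ by prescribing its values on homogeneous classes $p\otimes p'$ of degree $5$:
\begin{equation}\label{eq:v}
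\langle p\otimes p',v\rangle=\begin{cases}\int wpp'&\text{if $|p|$ is even,}\\0&\text{if $|p|$ is odd.}\end{cases}
\end{equation}
Then $v+Tv=\Delta_*(w\cap[M])$. Let $\beta v\in H_4(M\times M;\Z)=H_4(X;\Z)$ be its integral Bockstein, so that $\langle u,\beta v\rangle=\langle\Sq^1u,v\rangle$ for $u\in H^4(M\times M)$.

\begin{Lem}\label{lem:hurewicz}
The Hurewicz image of $c_3(M)$ in $H_4(E_3;\Z)$ is the image of $\beta v$.
\end{Lem}

Fix $h$ as in Lemma \ref{lem:lift}. By Lemma \ref{lem:hurewicz} its Hurewicz image in $H_4(B_3;\Z)$ has the form
\begin{equation}\label{eq:h}
h_\Z=\beta v+s,\qquad s\in H_4(A_3;\Z),
\end{equation}
where we suppress the maps of $X$ and $A_3$ to $B_3$. Transfers vanish on $A$, so for $u\in H^4(M\times M)$ we get
\begin{equation}\label{eq:tr}
\langle\tr(u),h\rangle=\langle u+Tu,\beta v\rangle=\langle\Sq^1u,v+Tv\rangle=\int w\,\Sq^1\Delta^*u.
\end{equation}
The values of $h$ on external squares cannot be read off from \eqref{eq:h}, since we do not know $s$. We find them by a bordism argument.

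\begin{Lem}\label{lem:square}
For every $y\in H^2(M)$ we have
$$\langle P(y),h\rangle=\int ww_3y+\int wy\,\Sq^1y.$$
\end{Lem}
\begin{proof}
Let $\ell(M,y)\in\Z/2$ be the difference of the two sides, and let $K=K(\Z/2,2)$ with fundamental class $\iota$. Map $M$ to $Z=K\times B\SO$ using $y$ and the stable normal bundle. By Lemma \ref{lem:sq}(2), applied to this $Z$, the restriction of $P(\iota)U$ to $A_3$ lies in the image of $\Sq^2$. Since $\Sq^1$ and $\Sq^2$ annihilate $H^0(ko)$, classes in the image of $\Sq^2$ vanish on $ko$-homology. So $\langle P(y),h\rangle$ depends only on the image of $h$ in the group $ko_4(E_3)$ of this $Z$, and that image is $c_3(M)$. By Lemma \ref{lem:classes}(4) it follows that $\ell$ is a well-defined homomorphism $\Omega_7^{\SO}(K)\to\Z/2$.

We record two of its properties. First, by Proposition \ref{prop:steenrod} and \eqref{eq:tr},
$$\langle P(y+y')+P(y)+P(y'),h\rangle=\int w\,\Sq^1(yy').$$
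The number $\int wy\,\Sq^1y$ has the same deviation from additivity, so $\ell(M,y)$ is additive in $y$. Second, for $x\in H^1(M)$, Lemma \ref{lem:sq}(3) and \eqref{eq:tr} give
$$\langle P(x^2),h\rangle=\langle\tr(x\otimes wx),h\rangle=\int w\,\Sq^1(wx^2)=\int ww_3x^2.$$
Since $\Sq^1x^2=0$, this says that $\ell(M,x^2)=0$.

The nonzero oriented bordism groups in degrees at most $7$ are $\Omega_0=\Omega_4=\Z$ and $\Omega_5=\Z/2$. The last is generated by $Q=\SU(3)/\SO(3)$, for which $w_2w_3\neq0$. Since $H_7(K;\Z)=\Z/2$, $H_3(K;\Z)=0$ and $H_2(K)=\Z/2$, the group $\Omega_7^{\SO}(K)$ has order at most $4$. Let $t$ generate $H^2(S^2)$ and put
$$g_1=[Q\times S^2,\,t],\qquad g_2=[Q\times S^2,\,t+w].$$
The pair of numbers $\big(\int ww_3y,\int wy\,\Sq^1y\big)$ is $(1,0)$ on $g_1$ and $(1,1)$ on $g_2$, so these two elements generate the group.

Because $2[Q]=0$, the cofibre sequence $\RP^2\to S^2\xrightarrow{2}S^2$ shows that the class of $Q\times S^2$ in $\Omega_7^{\SO}(S^2)$ comes from $\Omega_7^{\SO}(\RP^2)$. Thus $g_1$ has a representative of the form $(M',x^2)$, and $\ell(g_1)=0$. By additivity in $y$ we then have $\ell(g_2)=\ell(Q\times S^2,w)$. This is zero, since $w$ extends over $Q\times D^3$.
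\end{proof}

\begin{Thm}\label{thm:vanishing}
If $M$ is a closed connected oriented $7$-manifold, then $c_4(M)=0$. Consequently there is an equivariant map $M\times M\setminus\Delta\to S^{10}$.
\end{Thm}
\begin{proof}
Let $G$ be the Postnikov section of $ko$ with $\pi_0=\Z$, $\pi_1=\Z/2$ and no other homotopy. For every spectrum $C$ there is a natural exact sequence
\begin{equation}\label{eq:G}
H_3(C)\longrightarrow G_4(C)\longrightarrow H_4(C;\Z)\longrightarrow H_2(C),
\end{equation}
whose last map is reduction mod $2$ followed by the dual of $\Sq^2$.

\emph{Step 1: the image of $c_4(M)$ in $G_3(E_4)$ is zero.} The classes $\beta v$ and $s$ of \eqref{eq:h} add up to an element $\varphi\in H_4(F;\Z)$ which maps to $h_\Z$. We claim that $\langle\Sq^2\zeta,\varphi\rangle=0$ for every $\zeta\in H^2(F)$.

Let $uU$ be the restriction of $\zeta$ to $X$ and put $y=\Delta^*u$. The restriction of $\zeta$ to $A_3$ agrees with $uU$ on $Y$, so it has the form $(y+ax+\epsilon a^2)U$. Write $u'=(w\otimes1+1\otimes w)u$. Using Lemma \ref{lem:sq}, then \eqref{eq:h}, and finally $\Sq^1(u^2)=0$, we get
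\begin{align*}
\langle\Sq^2\zeta,\varphi\rangle&=\langle u^2+u',\beta v\rangle+\langle P(y),s\rangle\\
&=\langle u^2+u'+y\otimes y,\beta v\rangle+\langle P(y),h\rangle\\
&=\langle\Sq^1u',v\rangle+\int wy\,\Sq^1y+\langle P(y),h\rangle.
\end{align*}
By Lemma \ref{lem:square} the claim reduces to the identity $\langle\Sq^1u',v\rangle=\int ww_3y$, which is linear in $u$. By \eqref{eq:v} only the terms of $\Sq^1u'$ whose first factor has even degree contribute. With $x_1,x_2\in H^1(M)$, these terms are
\begin{align*}
&y\otimes w_3&&\text{for }u=y\otimes1,\\
&w\otimes\Sq^1y+1\otimes(w_3y+w\,\Sq^1y)&&\text{for }u=1\otimes y,\\
&(w_3x_1+wx_1^2)\otimes x_2+x_1^2\otimes wx_2&&\text{for }u=x_1\otimes x_2.
\end{align*}
In each case their restriction to the diagonal is $w_3y$. This proves the claim.

By \eqref{eq:G} the class $\varphi$ lifts to $G_4(F)$. Let $h'\in G_4(B_3)$ be the image of a lift. It maps to zero in $G_3(E_4)$ by \eqref{eq:cofibre}, while $h$ maps to $\pm c_4(M)$ by Lemma \ref{lem:classes}(2). The difference $h-h'$ has zero Hurewicz image, so it comes from $H_3(B_3)$. It is therefore enough to see that $H_3(B_3)\to H_2(E_4)$ is zero. The dual map sends $u\in H^2(B,A)$ to $a\cdot u|_B$. This class restricts to zero on $M\times M$ and on $A$, so it vanishes by Proposition \ref{prop:steenrod}.

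Step 1 shows that $c_4(M)$ lies in the lowest filtration of the Atiyah--Hirzebruch spectral sequence for $ko_3(E_4)$. In other words, it is represented by an element
$$e\in E^2_{1,2}=H_1(E_4;\pi_2ko)=H_1(B,A).$$
By Proposition \ref{prop:steenrod} the dual group $H^1(B,A)$ consists of the classes $d_x$, $x\in H^1(M)$, determined by $d_x|_B=\tr(1\otimes x)$.

\emph{Step 2: the case $w\neq0$.} The differential $E^2_{3,1}\to E^2_{1,2}$ is dual to the operation $\Sq^2\colon H^1(E_4)\to H^3(E_4)$. The pullback of $\Sq^2(d_xU)$ to $X$ is
$$(w\otimes1+1\otimes w)(x\otimes1+1\otimes x)U.$$
Its component of bidegree $(2,1)$ is $w\otimes x$, which is nonzero for $x\neq0$. So the differential is onto and $c_4(M)=0$.

\emph{Step 3: the case $w=0$.} Consider first $Z=\RP^\infty\times B\Spin$. By \eqref{eq:spin} and Proposition \ref{prop:steenrod} the bundle $\nu^{(2)}+4(L-1)$ admits a spin structure. Fix one, and use its Thom isomorphism to identify $ko_3(E_4)$ with $ko_3(B,A)$. For the generator $x$ of $H^1(\RP^\infty)$, the class $d_x$ is a based map $B/A\to\RP^\infty$. It induces a homomorphism
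$$\chi\colon ko_3(E_4)\longrightarrow\widetilde{ko}_3(\RP^\infty)=\Z/8.$$
By Lemma \ref{lem:classes}(4), $\chi\circ c_4$ is a homomorphism on $\Omega_7^{\Spin}(\RP^\infty)\cong\Omega_6^{\mathrm{Pin}^-}\cong\Z/16$ (see \cite{ABP69}). This cyclic group is generated by $\RP^7$, because $\RP^7$ has nonzero image in $H_7(\RP^\infty)$. There is an injective continuous map $\RP^7\to\R^{11}$ by \cite{Ree71} or \cite{Gde25}, so $c_4(\RP^7)=0$ by Lemma \ref{lem:classes}(1). Hence $\chi\circ c_4=0$.

Now choose a spin structure on $M$ and any $x\in H^1(M)$. They give a map $M\to\RP^\infty\times B\Spin$. By naturality of the spectral sequence, the element $\chi(c_4(M))=0$ is represented by $\langle d_x,e\rangle$ times the generator of $H_1(\RP^\infty;\pi_2ko)$. This generator is nonzero in $\widetilde{ko}_3(\RP^\infty)$, since the reduced $E^2$-term has order $8$ in total degree $3$. Thus $\langle d_x,e\rangle=0$ for all $x$, and so $e=0$.
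\end{proof}

\section{Construction of smooth embeddings in $\R^{11}$}\label{sec:embedding}

In this section $M$ is a closed connected $7$-manifold, not necessarily orientable, with an equivariant map $g\colon M\times M\setminus\Delta\to S^{10}$. Let $D\subset M$ be a closed $7$-disc with centre $o$, and put $M_0=M\setminus\Int D$. Then $M_0$ has a handle decomposition with handles of index at most $6$.

For a manifold $O$ let $\mathcal T(O,\R^m)$ be the space of smooth maps $\Phi\colon O\times O\to\R^m$ such that $\Phi(q,p)=-\Phi(p,q)$, $\Phi^{-1}(0)=\Delta$, and the derivative of $\Phi$ normal to $\Delta$ is injective. We use two known results. The first is from \cite{HH62}. The second is the quadratic case of the convergence theorem of embedding calculus, see \cite{GW99}, \cite{GKW03} and \cite{GK15}.

\begin{Prop}\label{prop:known}
\begin{enumerate}
\item The inclusion of the Stiefel manifold $V_{m,n}$ in the space of equivariant maps $S^{n-1}\to S^{m-1}$ is $(2m-2n-1)$-connected.
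\item Let $O$ be the interior of a compact manifold of dimension at most $m-3$ with handles of index at most $r$. Then the map $\mathrm{Emb}(O,\R^m)\to\mathcal T(O,\R^m)$, taking $f$ to $f(p)-f(q)$, is $(2m-3r-3)$-connected.
\end{enumerate}
\end{Prop}

Given an embedding $f\colon M\setminus\{o\}\to\R^{11}\subset S^{11}$, let $W$ be the closure of the complement in $S^{11}$ of a thin normal disc bundle over $f(M_0)$, with its corners rounded. The sphere $S=f(\partial D)$ lies in $\partial W$, and $f$ maps a collar of $\partial D$ in $D$ into $W$. By general position and Alexander duality, both $W$ and $\R^{11}\setminus f(M_0)$ are $3$-connected.

\begin{Lem}\label{lem:immersed}
There are an embedding $f\colon M\setminus\{o\}\to\R^{11}$ and an immersion $j\colon D\to W$ such that $j=f$ near $\partial D$ and $j(\Int D)\subset\Int W$.
\end{Lem}
\begin{proof}
Restrict $g$ to the boundary of a tubular neighbourhood of $\Delta$, which is the sphere bundle of $TM$. The inclusion in Proposition \ref{prop:known}(1) is $7$-connected for $(m,n)=(11,7)$. So after an equivariant homotopy $g$ is given there by a fibrewise injective linear map $\theta\colon TM\to\R^{11}$. Combining $\theta$ near the diagonal with a positive multiple of $g$ away from it, we obtain $\Phi\in\mathcal T(M,\R^{11})$.

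For $O=M\setminus\{o\}$ the map in Proposition \ref{prop:known}(2) is $1$-connected. Hence there is an embedding $f\colon O\to\R^{11}$ whose image in $\mathcal T(O,\R^{11})$ lies in the path component of the restriction of $\Phi$. In particular $df$ is homotopic to $\theta|_O$ through fibrewise injective maps, and the Gauss map
$$(p,q)\longmapsto\frac{f(p)-f(q)}{|f(p)-f(q)|}$$
is homotopic to the restriction of $g$.

Let $D'\subset\Int D$ be a slightly smaller concentric disc. The sphere $f(\partial D')$ defines an element of $\pi_6(\R^{11}\setminus f(M_0))$. This group is stable by the Freudenthal theorem. Spanier--Whitehead duality identifies it with the stable cohomotopy group $\{S^6\wedge (M_0)_+,S^{10}\}$, and it identifies our element with the class of the Gauss map $\partial D'\times M_0\to S^{10}$. This map is null-homotopic, because $g$ is defined on $D'\times M_0$, which has the homotopy type of a $6$-complex.

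So the restriction of $f$ to a collar of $\partial D$ extends to a map $D\to W\setminus\{\infty\}$. The derivative of $f$ on the collar extends to a fibrewise injective map $TD\to\R^{11}$, since $\theta$ is defined over $D$. Hirsch's immersion theorem \cite{Hir59}, applied relative to the collar, now gives $j$.
\end{proof}

We will not try to deform $j$ to an embedding. Instead we remove its double points at the cost of changing the topology of the disc, and then restore the topology by surgery. Submanifolds of $W$ are understood to meet $\partial W$ transversely and exactly in their boundary.

\begin{Lem}\label{lem:membrane}
For $f$ as in Lemma \ref{lem:immersed}, the sphere $S$ bounds a compact connected spin submanifold $N^7\subset W$.
\end{Lem}
\begin{proof}
We first show that the inclusion of the bottom cell $S^4\to M\Spin(4)$ is zero on $\pi_{10}$. By \cite{Tod62}, the group $\pi_{10}(S^4)\cong\Z/24\oplus\Z/3$ is generated by composites $S^{10}\to S^7\to S^4$, so it suffices to show that the inclusion is zero on $\pi_7$. The homomorphism $J\colon\pi_3(\SO(4))\to\pi_7(S^4)\cong\Z\oplus\Z/12$ is onto: the quaternionic Hopf bundle gives the Hopf map, and $\pi_3(\SO(3))$ gives the torsion. The element $J(\xi)$ is the attaching map of the top cell in the Thom space of the bundle $\xi$ over $S^4$. This bundle is spin, so $J(\xi)$ dies in $M\Spin(4)$.

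Now make $j$ self-transverse. It has no triple points, since $3\cdot7<2\cdot11$, so its double points form a closed $3$-dimensional submanifold of $\Int W$. The inclusion of this submanifold is null-homotopic, because $W$ is $3$-connected. Homotopic embeddings of a $3$-manifold in an $11$-manifold are ambient isotopic. Hence all double points lie in the interior of a smooth closed ball $C\subset\Int W$, whose boundary we may take transverse to $j$.

The set $j(D)\setminus\Int C$ is an embedded manifold, and it is framed by a trivialization of the normal bundle of $j$. It meets $\partial C$ in a framed $6$-manifold, which represents an element of $\pi_{10}(S^4)$. By the first paragraph and transversality, this $6$-manifold bounds a submanifold of $C$ whose normal bundle has a spin structure extending the one given by the framing. The union of the two pieces is a spin submanifold of $W$ with boundary $S$. Let $N$ be its component containing $S$.
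\end{proof}

\begin{Lem}\label{lem:surgery}
Let $W$ be a $3$-connected $11$-manifold. If an embedded $6$-sphere $S\subset\partial W$ bounds a compact connected spin submanifold $N^7\subset W$, then it bounds a smoothly embedded $7$-disc which coincides with $N$ near $S$.
\end{Lem}

The proof is in Section \ref{sec:proofs}. Its main point is that $\pi_3(\SO(4))\to\pi_3(\SO)$ is onto, so that surgery on any $3$-sphere in $N$ can be carried out inside $W$ for a suitable framing.

\begin{Thm}\label{thm:criterion}
For a closed smooth $7$-manifold $M$ the following are equivalent:
\begin{enumerate}
\item $M$ embeds smoothly in $\R^{11}$;
\item there is an injective continuous map $M\to\R^{11}$;
\item there is an equivariant map $M\times M\setminus\Delta\to S^{10}$.
\end{enumerate}
\end{Thm}
\begin{proof}
Clearly (1) implies (2), and (2) implies (3) by taking the Gauss map. Assume (3). We may treat each component separately, so let $M$ be connected. By Lemmas \ref{lem:immersed}, \ref{lem:membrane} and \ref{lem:surgery}, the sphere $S$ bounds a smooth disc in $W$ which continues $f(M_0)$ smoothly. The union of this disc with $f(M_0)$ is a closed submanifold of $S^{11}$, diffeomorphic to $M\#\Sigma$ for some homotopy $7$-sphere $\Sigma$. Every homotopy $7$-sphere embeds smoothly in $S^9$ \cite{Bri66}. An ambient connected sum with a copy of $-\Sigma$ therefore gives a smooth embedding of $M$ in $S^{11}$, and so in $\R^{11}$.
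\end{proof}

Theorems \ref{thm:vanishing} and \ref{thm:criterion} together give our main result.

\begin{Thm}\label{thm:main}
Every closed orientable smooth $7$-manifold embeds smoothly in $\R^{11}$. There is a closed orientable $7$-manifold which does not embed in $\R^{10}$, and there is a closed non-orientable $7$-manifold which does not embed in $\R^{11}$.
\end{Thm}
\begin{proof}
Only the examples remain. A closed $7$-manifold embedded in $\R^{7+k}$ has $\overline w_k=0$. The manifold $\SU(3)/\SO(3)\times S^2$ has $\overline w_3=w_3\neq0$. The manifold $\RP^4\times\RP^2\times S^1$ has $\overline w_4=\overline w_3(\RP^4)\times\overline w_1(\RP^2)\neq0$.
\end{proof}

\section{Proofs of lemmas \ref{lem:lift}, \ref{lem:hurewicz} and \ref{lem:surgery}}\label{sec:proofs}

\subsection{Proof of Lemma \ref{lem:lift}}
\begin{proof}
We have to show that $\partial c_3(M)=0$ in $ko_3(A_3)$. Cohen's theorem \cite{Coh85} says that a closed manifold of dimension $n>1$ immerses in $\R^{2n-\alpha(n)}$, where $\alpha(n)$ is the number of ones in the binary expansion of $n$. So $M$ immerses in $\R^{11}$. By Lemma \ref{lem:classes}(2) and (3), the image of $\partial c_3(M)$ in $ko_2(A_4)$ is zero.

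Let $P_k=\RP^\infty/\RP^{k-1}$ be the Thom space of $kL$. By \eqref{eq:spin} and the Thom isomorphism, the map $ko_3(A_3)\to ko_2(A_4)$ is the map
$$ko_6(M_+\wedge P_3)\longrightarrow ko_6(M_+\wedge P_4)$$
induced by the collapse $P_3\to P_4$. Since $4L$ is spin, we also have $ko\wedge P_4\simeq\Sigma^4ko\wedge\RP^\infty_+$. Composing with the projection of $\RP^\infty$ to a point we obtain a map $\rho\colon ko\wedge P_3\to\Sigma^4ko$, and $\rho_*\partial c_3(M)=0$ in $ko_2(M)$.

The last map in the cofibre sequence $S^3\to P_3\to P_4\to S^4$ induces the transfer $ko_i(\RP^\infty)\to\pi_iko$ of the universal double cover. This transfer is multiplication by $2$ on the summand of the base point. It is an isomorphism on the reduced summand $\Z/2$ for $i=1,2$, since the Kahn--Priddy map takes $\RP^1$ to $\eta$. As $\pi_3ko=0$, we conclude that
$$ko_3(P_3)=\Z/2,\qquad ko_4(P_3)=0,\qquad ko_5(P_3)=ko_6(P_3)=\Z/2,$$
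and that $\rho$ is an isomorphism on $\pi_5$ and $\pi_6$.

Thus the Atiyah--Hirzebruch spectral sequence of $M$ with coefficients in $ko\wedge P_3$ has three terms in total degree $6$, namely $H_3(M)$, $H_1(M)$ and $H_0(M)$. The image of $\partial c_3(M)$ in $H_3(M)$ is the projection to $M$ of the dual of $a^{10}$ in the projective bundle of $TM$. It is Poincar\'e dual to $\overline w_4$, which is zero by \eqref{eq:wu}.

The map $\rho$ takes the other two terms isomorphically to the terms $E^2_{1,1}$ and $E^2_{0,2}$ for $ko_2(M)$. No nonzero differential arrives at either of these. For the first this is because $\Sq^2$ vanishes on $H^1(M)$, and for the second because the base point splits off. Hence $\rho_*$ is injective on elements with zero image in $H_3(M)$, and $\partial c_3(M)=0$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:hurewicz}}
\begin{proof}
As in the proof of Lemma \ref{lem:classes}(1), Poincar\'e duality identifies $H_4(E_3;\Z)$ with $H^{10}(V;\Z)$. It takes the Hurewicz image of $c_3(M)$ to the integral Euler class of $10L$, which is the Bockstein $\beta(a^9)$. Let $\widehat v\in H^9(M\times M)$ be Poincar\'e dual to $v$. Duality turns the projection of a double cover into the transfer, so it takes the image of $\beta v$ to the restriction to $V$ of $\beta\tr(\widehat v)$. Signs do not matter, as all these classes have order at most $2$.

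To compare the two classes we use a relation in $H^*(V)$ of the kind found in \cite{Hae61}. The normal bundle of $A$ in $B$ is $TM\otimes L$. Let $\Delta_!\colon H^2(A)\to H^9(B)$ be the Gysin map. We claim that
\begin{equation}\label{eq:gysin}
\Delta_!(a^2+w)=a^9+a^3P(w_3)+\tr(\widehat v).
\end{equation}
On $M\times M$ the left side restricts to the dual of $\Delta_*(w\cap[M])=v+Tv$, and so does the right side. On $A$ the left side restricts to the product of $a^2+w$ with the mod $2$ Euler class of $TM\otimes L$, that is, to
$$(a^2+w)(a^7+wa^5+w_3a^4+w^2a^3)=a^9+w_3a^6+ww_3a^4+w^3a^3.$$
By \eqref{eq:wu} this is also the restriction of the right side. So \eqref{eq:gysin} follows from Proposition \ref{prop:steenrod}.

The image of $\Delta_!$ vanishes on $B\setminus A\simeq V$. Hence $a^9=a^3P(w_3)+\tr(\widehat v)$ on $V$, and it remains to show that $\beta(a^3P(w_3))=0$. The class $w_3$ is the reduction of the integral class $\beta w$. As this has odd degree, its external square is an integral class twisted by $L$ which reduces to $P(w_3)$. The Euler class of $3L$ is twisted in the same way and reduces to $a^3$. Their product is an untwisted integral lift of $a^3P(w_3)$, so the Bockstein vanishes.
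\end{proof}

\subsection{Proof of Lemma \ref{lem:surgery}}
\begin{proof}
We begin by determining which surgeries on $N$ can be performed inside $W$. Let $S^i\subset\Int N$, $1\leq i\leq3$, be an embedded sphere with a framing of its normal bundle in $N$. Since $N$ and $W$ are spin, the normal bundle of $N$ in $W$, which has rank $4$, is trivial over $S^i$. Push $S^i$ off $N$ along a nowhere zero section of this bundle.

We may assume that the push-off is null-homotopic in $W\setminus N$. For $i\leq2$ this is automatic, because $W\setminus N$ is $2$-connected by general position. For $i=3$ note that $\pi_3(W\setminus N)=H_3(W\setminus N;\Z)$ is generated by the meridian of $N$, since $N$ is connected and $H_3(W;\Z)=0$. Changing the section by a map $S^3\to S^3$ of degree $d$ adds $d$ meridians to the push-off, so a suitable section exists.

By general position we obtain an embedded disc $D^{i+1}\subset\Int W$ which meets $N$ exactly in its boundary $S^i$ and leaves $N$ along the chosen section. Its normal bundle is trivial of rank $10-i$, so the framing of $S^i$ defines an element
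$$\omega\in\pi_i(V_{10-i,\,7-i}),\qquad V_{10-i,\,7-i}=\SO(10-i)/\SO(3).$$
If $\omega=0$, the framing extends over the disc. It then gives a handle $D^{i+1}\times D^{7-i}\subset W$ meeting $N$ in $S^i\times D^{7-i}$, and the result of the surgery is again a submanifold of $W$.

The space $V_{10-i,7-i}$ is $2$-connected, so every surgery with $i=1,2$ is possible. Since $N$ is spin, finitely many such surgeries, chosen to preserve the spin structure, make it $2$-connected.

For $i=3$ a change of framing by an element of $\pi_3(\SO(4))$ changes $\omega$ by the image of that element under
$$\pi_3(\SO(4))\longrightarrow\pi_3(\SO(7))\longrightarrow\pi_3(V_{7,4}).$$
Both maps are onto, and the first one kills the clutching function of $TS^4$. So every embedded $3$-sphere in $N$ has a framing with $\omega=0$, and this framing may be changed by any multiple of that clutching function. This is exactly the freedom used by Kervaire and Milnor in \cite[\S\S5--6]{KM63} to kill the middle homology. We include their argument.

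Put $H=H_3(N;\Z)$. Every $\lambda\in H$ is represented by an embedded sphere, and we frame it so that $\omega=0$. Let $N_0$ be the complement of an open tubular neighbourhood of this sphere, and let $N'$ be the result of the surgery, which is again $2$-connected. Let $\mu,\varepsilon\in H_3(N_0;\Z)$ be the classes of the meridian and of the parallel given by the framing. Then
$$H=H_3(N_0;\Z)/\langle\mu\rangle,\qquad H':=H_3(N';\Z)=H_3(N_0;\Z)/\langle\varepsilon\rangle,$$
and $\varepsilon$ maps to $\lambda$. Since $S^4$ has Euler characteristic $2$, the permitted changes of framing add to $\varepsilon$ any even multiple of $\mu$.

If $\lambda$ generates an infinite cyclic direct summand, then $\mu=0$ by Poincar\'e duality, and $H'=H/\langle\lambda\rangle$. So we can always replace $H$ by its torsion subgroup.

Suppose now that $H$ is finite and nonzero. We show that its order can be lowered. We have $H_4(N;\Z)=0$, so $\mu$ has infinite order, and there is a unique homomorphism $\lk\colon H_3(N_0;\Z)\to\Q$ with $\lk(\mu)=1$. Modulo $\Z$ it induces $\pm b(\lambda,-)$, where $b$ is the nonsingular symmetric linking form on $H$. If $\lambda\neq0$ has order $l$, then $l\varepsilon=l'\mu$ for some integer $l'$, and we can choose the framing so that $|l'|\leq l$.

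If $l'=0$, then $\mu$ has infinite order in $H'$. So the torsion subgroup of $H'$ injects into $H'/\langle\mu\rangle=H/\langle\lambda\rangle$, and passing to this subgroup lowers the order. If $l'\neq0$, then $H'$ is finite of order $|H|\cdot|l'|/l$.

We are therefore done unless $|l'|=l$ for every $\lambda\neq0$. In that case $b(\lambda,\lambda)=0$ for all $\lambda$. By symmetry $2b=0$, and hence $2H=0$. Fix $\lambda\neq0$, so that $2\varepsilon=\pm2\mu$. Since $b$ is nonsingular there is $\varepsilon'\in H_3(N_0;\Z)$ with $\lk(\varepsilon')=1/2$, and then $2\varepsilon'=\mu$. In $H'$ we have $2\mu=0$. We also have $\mu\neq0$ there, for an equation $\mu=d\varepsilon$ would force $d$ to be even (map it to $H$) and equal to $\pm1$ (apply $\lk$). So $H'$ has the same order as $H$ but contains an element of order $4$. The exceptional case therefore does not occur for $N'$, and the order can be lowered.

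After finitely many surgeries $N$ is $3$-connected. Its boundary is $S^6$, so it is contractible by Poincar\'e duality, and it is diffeomorphic to $D^7$ by the $h$-cobordism theorem. None of the surgeries changes $N$ near $S$.
\end{proof}

\end{document}
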